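\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[square,authoryear]{natbib}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathscr M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Exit}{\mathsf{Exit}}
\DeclareMathOperator{\cyc}{cyc}
\title[The planar random-cluster model with $q<1$]{The planar random-cluster model with $q<1$ starts to percolate at order $\sqrt q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In the random-cluster model on~$\Z^2$, a set of open edges receives a factor~$v=p/(1-p)$ for each edge and a factor~$q$ for each cluster. The phase transition is predicted to occur at the self-dual point~$v=\sqrt q$. \citet{BDC} proved this for~$q\geq1$, using positive association. For~$q<1$ positive association fails, and the known bounds allowed the transition to occur anywhere between order~$q$ and order one. We prove that it occurs at order~$\sqrt q$: for a universal~$c>0$, connection probabilities decay exponentially under all boundary conditions when~$v\leq c\sqrt q$, and there is a unique infinite cluster when~$v\geq\sqrt q/c$.
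\end{abstract}
\maketitle

\section{Introduction}

Let~$U$ be a finite subset of~$\Z^2$, let~$E(U)$ be the set of lattice edges with both endpoints in~$U$, and let~$\partial U$ be the set of vertices of~$U$ with a neighbor outside~$U$. A \textbf{configuration} is a set~$\omega\subset E(U)$, whose edges are called \textbf{open}, and a \textbf{cluster} is the vertex set of a component of the graph~$(U,\omega)$. A \textbf{boundary condition} is a partition~$\pi$ of~$\partial U$. Identifying the vertices in each block of~$\pi$ turns~$(U,\omega)$ into a graph~$\omega^\pi$ with~$k(\omega^\pi)$ components. For~$0<p<1$ and~$q>0$, the \textbf{random-cluster measure} of \citet{FK} is
\begin{equation*}
\phi_U^\pi(\omega)\propto v^{|\omega|}q^{k(\omega^\pi)}\,,\qquad\text{where }v\coloneqq\frac p{1-p}\,.
\end{equation*}
The case~$q=1$ is Bernoulli percolation, the integers~$q\geq2$ describe the Potts models, and random spanning trees and forests arise as~$q\to0$.

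Planar duality exchanges~$v$ and~$q/v$, so an infinite cluster is predicted to appear at~$v=\sqrt q$. This is a theorem of \citet{Kesten} for~$q=1$ and of \citet{BDC} for every~$q\geq1$. These proofs rest on the FKG inequality, which is false for~$q<1$. In that range, comparison with Bernoulli percolation shows that all clusters are finite when~$v<q$ and that an infinite cluster exists when~$v>1$. \citet{BFO} recently enlarged both regions by comparing with inhomogeneous percolation. To our knowledge, no bound has improved on the orders~$q$ and~$1$ as~$q\to0$, and it was not known whether the threshold tends to zero with~$q$.

\subsection{Main results}

Let~$\Lambda_n\coloneqq[-n,n]^2\cap\Z^2$, and write~$0\leftrightarrow\partial\Lambda_n$ if an open path connects the origin to~$\partial\Lambda_n$. A \textbf{random-cluster measure on~$\Z^2$} is a subsequential weak limit of measures on the boxes~$\Lambda_N$ with noncrossing boundary conditions, such as the free and the wired ones.

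\begin{theorem}\label{th:main}
There are universal constants~$c>0$ and~$C<\infty$ such that the following holds for all~$0<q\leq1$.
\begin{enumerate}
\item[(a)] If~$v\leq c\sqrt q$, then every~$n\geq1$ and every boundary condition~$\pi$ satisfy
\begin{equation*}
\phi^\pi_{\Lambda_n}(0\leftrightarrow\partial\Lambda_n)\leq16\exp\bigl(-n\,e^{-C(1+v/q)}\bigr)\,.
\end{equation*}
In particular, under every random-cluster measure on~$\Z^2$ all clusters are almost surely finite.
\item[(b)] If~$v\geq\sqrt q/c$, then under every random-cluster measure on~$\Z^2$ there is almost surely exactly one infinite cluster.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:main} determines the order of the percolation threshold as~$q\to0$ and confirms the self-dual prediction up to a constant factor. We do not prove that there is a single critical point between~$c\sqrt q$ and~$\sqrt q/c$, or that it equals~$\sqrt q$.

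The next theorem shows that the length~$e^{C(1+v/q)}$ in part~(a) is optimal up to the value of~$C$.

\begin{theorem}\label{th:lower}
There is a universal constant~$C<\infty$ such that, for~$0<q\leq1$ and~$n\geq1$, every random-cluster measure~$\phi$ on~$\Z^2$ satisfies
\begin{equation*}
\phi(0\leftrightarrow\partial\Lambda_n)\geq1-C\,\frac qv\log(n+1)\,.
\end{equation*}
\end{theorem}

\subsection{Proof overview}\label{ssec:overview}

Let~$\beta\coloneqq1+v/q$. When~$q\ll v\ll1$, an edge that merges two clusters earns the large factor~$v/q$, and an edge that closes a cycle pays the small factor~$v$. At short distances the configuration therefore resembles a uniform spanning tree. Two defects compete: at each dyadic scale, the tree is cut with probability of order~$1/\beta$ and acquires a cycle with probability of order~$v$. We show that the cuts destroy all long connections within~$C\beta$ scales, and that the cycles are harmless for~$c/v$ scales. The first number is the smaller one when~$v$ is a small multiple of~$\sqrt q$.

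We control the cuts with the device by which \citet{BouRabee} proved that sandpile avalanches on~$\Z^2$ are finite. There, a logarithmically divergent sum over two-component spanning forests is restricted to the forests that a large avalanche forces. The two trees are then joined along one of~$\mathscr L$ edges, each choice having weight~$1/\mathscr L$, and the sum becomes an expectation over one tree that is governed by an effective conductance. We read this comparison in the opposite direction, to bound one large cluster by pairs of large clusters, and we weight each joining edge by the current through it. There are three steps.
\begin{enumerate}
\item Divide an annulus into an inner, a middle, and an outer part. For a cluster~$K$ that crosses the annulus, let~$\cC(K)$ be the effective conductance across the middle part of the lattice graph on~$K$, with the open cycles contracted. We prove that
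\begin{equation}\label{ov:join}
\EE\sum_K\frac1{\cC(K)}\leq3\beta\,\EE\bigl[X_{\rm in}+X_{\rm out}\bigr]\,,
\end{equation}
where~$X_{\rm in}$ and~$X_{\rm out}$ count the clusters that cross the inner and the outer part.
\item Suppose that the middle part consists of~$m$ of the first~$c/v$ dyadic scales, and that each of its vertices lies in a crossing cluster with probability at most~$\theta$. We prove that, after discarding an event of probability at most~$Cvm$,
\begin{equation}\label{ov:energy}
\EE\sum_K\cC(K)\leq\frac{C\sqrt\theta}m\,.
\end{equation}
\item We combine~\eqref{ov:join} and~\eqref{ov:energy} over~$C\beta$ scales to find an annulus of fixed shape that is unlikely to be crossed under any boundary condition. A Peierls argument and duality then give Theorem~\ref{th:main}.
\end{enumerate}

\medskip\noindent\textbf{Step 1.} The bound~\eqref{ov:join} is Proposition~\ref{pr:join}. Along an open path across~$K$, the voltage drops by one, and it drops only on edges whose removal splits~$K$. We close such an edge and then sum over all the ways to join the two pieces again. The result is the total current between the pieces, which is at most~$\cC(K)$. This current vanishes unless both pieces are large, so the many cuts that remove a small piece never enter. By planarity, the number of adjacent pairs of large clusters is at most three times the number of large clusters.

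\medskip\noindent\textbf{Step 2.} The bound~\eqref{ov:energy} comes from Proposition~\ref{pr:cutoff}, which provides cutoff functions that are constant on every open cycle. We obtain them by flattening a linear cutoff near the cycles, from the largest scale down. This costs a bounded factor on average, provided that a cycle appears at each scale with conditional probability at most~$Cv$. We prove this last bound by induction on the scale. Its main input is Proposition~\ref{pr:cycle}, which bounds the probability of a long cycle by~$Cv$ times the energy of a cutoff function that is constant on the short cycles. The proof of Proposition~\ref{pr:cycle} is dual to Step~1: it removes a path from a cycle and sums over the ways to put a path back.

\medskip\noindent\textbf{Step 3.} By the Cauchy--Schwarz inequality, \eqref{ov:join} and~\eqref{ov:energy} give a recursion that bounds the mean number of clusters crossing~$m$ scales by about~$\beta\sqrt\theta/m$. So~$\sqrt\theta$ is halved after about~$\beta\sqrt\theta$ further scales. These numbers form a geometric series with sum of order~$\beta$. Once~$\beta\sqrt\theta$ is small, the same recursion makes a crossing of a single scale unlikely. This is Proposition~\ref{pr:annulus}.

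\subsection{Related work}

\subsubsection{Physics literature}
The free energy at the self-dual point was computed by \citet{Baxter}. In the limit~$q\to0$ with~$v/q$ fixed, the model becomes a random forest called the arboreal gas. \citet{CJSSS} and \citet{JS} identified the planar arboreal gas with an asymptotically free sigma model, which predicts a correlation length exponential in~$v/q$, and \citet{DGS} studied the arboreal gas numerically. Theorems~\ref{th:main} and~\ref{th:lower} establish a length of this form throughout the range~$q\leq v\leq c\sqrt q$.

\subsubsection{Random-cluster measures with $q<1$}
The book of \citet{Grimmett} describes the classical results and the obstacles in this range. Much recent work concerns negative correlation as a substitute for the FKG inequality; see \citet{CR} and \citet{TZ}, and \citet{Park} for regular trees. Our proof uses no correlation inequality and no monotonicity in~$v$ or in the boundary condition.

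\subsubsection{Random forests}
\citet{BCHS} proved polynomial decay for the planar arboreal gas and recorded the conjecture of exponential decay, which follows by letting~$q\to0$ in Theorem~\ref{th:main}(a). In dimensions three and higher the arboreal gas percolates at low temperature \citep{BCH}. Exponential decay for planar~$O(n)$ spin models with~$n\geq3$ was recently announced by \citet{OpenAI} and \citet{DHY}.

Several of our tools have earlier sources. Each tree of the arboreal gas is a uniform spanning tree of its vertex set, a fact central to the work of \citet{HH}, and \citet{GKRZ} split and merged trees to study forests on expanders. The relation between two-component forests and effective resistance is due to Kirchhoff; see \citet{KKW} and \citet{LevinePeres} for its use on the lattice. Section~\ref{sec:cutoff} sorts defects by scale in the manner of \citet{Gacs}, and Section~\ref{sec:cycles} uses the loop-erasure formula behind the algorithm of \citet{Wilson}.

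\subsection{Notation and conventions}

\begin{itemize}
\item Throughout, $0<q\leq1$ and~$\beta=1+v/q$.
\item Distances and diameters refer to the maximum norm~$|\cdot|$. We let~$\Lambda_r(x)\coloneqq\{y\in\Z^2:|y-x|\leq r\}$ and~$A(r,R)\coloneqq\{y\in\Z^2:r\leq|y|\leq R\}$.
\item Paths, cycles, and clusters of a configuration~$\omega$ are those of the lattice graph~$(U,\omega)$, without the identifications of the boundary condition. For~$W\subset U$, we let~$\omega[W]\coloneqq\omega\cap E(W)$.
\item Cycles are simple. In a multigraph, a loop and a pair of parallel edges count as cycles, and a walk specifies the edges that it uses.
\item The letters~$c$ and~$C$ denote positive universal constants whose values may differ between occurrences.
\end{itemize}

\subsection*{Use of artificial intelligence}
This paper, including its proofs, was produced by an AI model. It has not been refereed or formalized.

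\section{Preliminaries}

\subsection{Random-cluster measures on subgraphs}

Let~$\cM(U)$ be the finite set of measures obtained from the measures~$\phi_U^\pi$ by choosing a set~$E\subset E(U)$ of \textbf{available} edges and conditioning on~$\omega\subset E$. Opening an available edge multiplies the probability of~$\omega$ by
\begin{equation}\label{pre:open}
v\quad\text{if its endpoints are connected in }\omega^\pi\,,\qquad v/q\quad\text{otherwise}\,.
\end{equation}
Both factors are at most~$\beta$. Closing an edge~$e$ of a cycle divides the probability by~$v$, so every~$\phi\in\cM(U)$ satisfies
\begin{equation}\label{pre:cycle-edge}
\phi(e\text{ lies on a cycle of }\omega)\leq v\,.
\end{equation}

\begin{lemma}\label{le:markov}
Let~$\omega$ have a law in~$\cM(U)$.
\begin{enumerate}
\item[(i)] For~$W\subset U$, the law of~$\omega[W]$ given the edges outside~$E(W)$ belongs to~$\cM(W)$.
\item[(ii)] Given that a set~$K$ is a cluster, the law of~$\omega\setminus\omega[K]$ belongs to~$\cM(U)$.
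\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), put two vertices of~$\partial W$ in the same block when they are connected in~$(\omega\setminus\omega[W])^\pi$. For~(ii), make the edges meeting~$K$ unavailable and merge the blocks of~$\pi$ that meet~$K$. In both cases the new number of components differs from~$k(\omega^\pi)$ by a constant.
\end{proof}

\subsection{Electrical networks}

On a finite connected multigraph, the \textbf{energy} of a function~$f$ is~$\cE(f)\coloneqq\sum_{xy}(f(x)-f(y))^2$, with one term for each edge. For disjoint nonempty vertex sets~$I$ and~$O$, the \textbf{voltage} is the function of least energy among those equal to one on~$I$ and zero on~$O$, and its energy is the \textbf{effective conductance}~$\cC(I\leftrightarrow O)$. We use the following facts from \citet[Chapter~2]{LP}.

The net current~$\sum_{y\sim x}(f(x)-f(y))$ of the voltage~$f$ out of a vertex~$x$ is zero off~$I\cup O$, nonpositive on~$O$, and nonnegative on~$I$, where it sums to~$\cC(I\leftrightarrow O)$. Summing over an arbitrary vertex set~$W$ gives
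\begin{equation}\label{pre:flux}
\sum_{xy:\,x\in W,\,y\notin W}\bigl(f(x)-f(y)\bigr)\leq\cC(I\leftrightarrow O)\,.
\end{equation}
In a multigraph without loops, give a walk~$y_0,\ldots,y_t$ the \textbf{weight}~$\prod_{0<i<t}1/\deg(y_i)$. Then
\begin{equation}\label{pre:walks}
\text{the walks from~$I$ to~$O$ with no interior vertex in~$I\cup O$ have total weight }\cC(I\leftrightarrow O)\,.
\end{equation}

\subsection{Excursions and rooted forests}\label{ssec:excursions}

Let~$\Gamma$ be a nonempty vertex set in a finite connected multigraph without loops, and let~$F(\Gamma)$ be the number of spanning forests \textbf{rooted at}~$\Gamma$, that is, with exactly one vertex of~$\Gamma$ in each tree. An \textbf{excursion} is a walk of positive length that has both ends, and no interior vertex, in~$\Gamma$. An \textbf{extension} of~$\Gamma$ is a walk~$x_0,\ldots,x_{m+1}$ with~$m\geq0$ such that~$x_0\in\Gamma$, the vertices~$x_1,\ldots,x_m$ are distinct and outside~$\Gamma$, and~$x_{m+1}\in\Gamma\cup\{x_1,\ldots,x_m\}$. The extension \textbf{occurs} at time~$s$ in an excursion if it equals the chronological loop-erasure of the first~$s$ steps followed by the next step. Every extension satisfies
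\begin{equation}\label{pre:extension}
\sum_{\text{excursions }\sigma}(\text{weight of }\sigma)\cdot(\text{number of occurrences in }\sigma)=\frac{F(\Gamma\cup\{x_1,\ldots,x_m\})}{F(\Gamma)}\,.
\end{equation}
This is the standard computation of \citet[Chapter~9]{LL}, which we recall. Let~$\Gamma_i\coloneqq\Gamma\cup\{x_1,\ldots,x_i\}$. The possible continuations from~$x_{m+1}$ contribute a factor one, since random walk eventually hits~$\Gamma$. The visit to~$x_i$ and the closed walks erased at~$x_i$ contribute the diagonal entry at~$x_i$ of the inverse Laplacian with zero boundary values on~$\Gamma_{i-1}$. By Cramer's rule and the matrix-tree theorem, this entry is~$F(\Gamma_i)/F(\Gamma_{i-1})$, and the product over~$i$ telescopes.

\section{Reduction to one annulus}

In this section we deduce Theorems~\ref{th:main} and~\ref{th:lower} from two propositions. For integers~$1\leq r<R$, a \textbf{crossing cluster} of~$A(r,R)$ is a cluster of~$\omega[A(r,R)]$ that contains a vertex of norm~$r$ and a vertex of norm~$R$. Let~$X(r,R)$ be the number of crossing clusters, and for integers~$j\geq0$ and~$m\geq1$ let
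\begin{equation*}
M(j,m)\coloneqq\max\bigl\{\EE_\phi\bigl[X(2^j,2^{j+m})\bigr]:\phi\in\cM(A(2^j,2^{j+m}))\bigr\}\,.
\end{equation*}
By Lemma~\ref{le:markov}(i), the number~$M(j,m)$ also bounds the conditional mean number of crossing clusters of any translate of this annulus inside a larger set, given the other edges.

\begin{proposition}\label{pr:annulus}
There are universal constants~$c>0$ and~$C<\infty$ such that, if~$v\beta\leq c$, then~$M(j,1)\leq8^{-25}$ for some~$j\leq C\beta$.
\end{proposition}

\begin{proposition}\label{pr:long}
There are universal constants~$c>0$ and~$C<\infty$ such that the following holds. If~$r\geq1$, $v\log(r+1)\leq c$, and~$\Lambda_{2r}\subset U$, then every~$\phi\in\cM(U)$ satisfies
\begin{equation*}
\phi(\text{a cycle of diameter at least~$r/2$ meets }\Lambda_r)\leq Cv\,.
\end{equation*}
\end{proposition}

Proposition~\ref{pr:annulus} is proved in Sections~\ref{sec:join}--\ref{sec:cycles}, and Proposition~\ref{pr:long} in Sections~\ref{sec:cutoff}--\ref{sec:cycles}.

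\begin{proof}[Proof of Theorem~\ref{th:main} assuming Proposition~\ref{pr:annulus}]
\emph{Step 1.} We prove~(a). If~$v\leq c\sqrt q$, then~$v\beta=v+v^2/q\leq c+c^2$, so for small~$c$ Proposition~\ref{pr:annulus} applies. Let~$r\coloneqq2^j$ for the~$j$ that it provides, and let~$k\coloneqq\lfloor n/r\rfloor-3$. We show that the probability in~(a) is at most~$2^{-k}\leq16\cdot2^{-n/r}$, and we may assume that~$k\geq1$.

Round the vertices of an open path from~$0$ to~$\partial\Lambda_n$ down to the grid~$r\Z^2$ and erase loops. The first~$k$ steps form a self-avoiding path~$0,y_1,\ldots,y_k$ in this grid. Each annulus~$y_i+A(r,2r)$ lies in~$\Lambda_n$ and has a crossing cluster. At least~$k/25$ of the~$y_i$ are congruent modulo~$5r$, and their annuli are disjoint. There are at most~$4^k$ grid paths, so by Lemma~\ref{le:markov}(i) the probability is at most~$4^k(8^{-25})^{k/25}=2^{-k}$. The same bound holds for every measure in~$\cM(\Lambda_n)$. By Lemma~\ref{le:markov}(i), it passes to larger boxes and to their weak limits.

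\emph{Step 2.} We prove~(b). A noncrossing boundary condition makes~$\Lambda_N$ a planar graph, and the duals of the closed edges form a random-cluster configuration on the dual graph, with~$v$ replaced by~$q/v$ \citep[Section~6.1]{Grimmett}. Fix a finite set~$W$ of dual vertices, condition on the dual edges outside~$E(W)$, and let~$N\to\infty$. This shows that, under every random-cluster measure on~$\Z^2$,
\begin{equation}\label{red:dual}
\text{the dual configuration in~$W$ is a mixture of laws in~$\cM(W)$ with parameters~$q/v$ and~$q$}\,.
\end{equation}
If~$v\geq\sqrt q/c$, then~$q/v\leq c\sqrt q$, so Step~1 applies to the dual configuration. A dual cycle around~$\Lambda_n$ crosses the positive horizontal axis at some distance~$t\geq n$ from the origin and has diameter at least~$t$. Summing the exponential bound over~$t$ shows that the probability of such a cycle tends to zero as~$n\to\infty$. If all clusters were finite, every box would be surrounded by a dual cycle, so an infinite cluster exists almost surely. Two infinite clusters would be separated by an infinite dual path, which Step~1 excludes.
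\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower} assuming Proposition~\ref{pr:long}]
If no open path connects~$0$ to~$\partial\Lambda_n$, then a dual cycle inside~$[-n,n]^2$ surrounds~$0$. Let~$r\geq1$ be the least power of two such that this cycle lies within distance~$r$ of the dual vertex~$(\frac12,\frac12)$. Then~$r\leq2n$, and the cycle has diameter at least~$r/2$. If~$(q/v)\log(2n+1)\leq c$, then by~\eqref{red:dual} and Proposition~\ref{pr:long} each value of~$r$ arises with probability at most~$Cq/v$, and we sum over~$r$. Otherwise the claimed bound is negative once~$C$ is large.
\end{proof}

\section{Joining two clusters}\label{sec:join}

In this section we prove the bound~\eqref{ov:join}. Fix integers~$1\leq r<r'<R'<R$ and a measure~$\phi\in\cM(A(r,R))$. For a crossing cluster~$K$, form the network of all available edges, open or closed, with both endpoints in~$K$, and contract the edges that lie on cycles of~$\omega$. Let~$\cC(K)$ be the effective conductance in this network between the images of~$\{|x|\leq r'\}$ and~$\{|x|\geq R'\}$, with~$\cC(K)\coloneqq\infty$ if these images intersect. When~$\cC(K)<\infty$, let~$f_K$ be the voltage, viewed as a function on~$K$. Both~$\cC(K)$ and~$f_K$ depend only on the set~$K$ and on the cycles of~$\omega$.

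\begin{proposition}\label{pr:join}
With the sum running over the crossing clusters of~$A(r,R)$, we have
\begin{equation*}
\EE\sum_K\frac1{\cC(K)}\leq3\beta\,\EE\bigl[X(r,r')+X(R',R)\bigr]\,.
\end{equation*}
\end{proposition}

\begin{proof}
In every vertex set~$K$ that contains vertices of norms~$r$ and~$R$, mark one vertex~$a_K$ of norm~$r$ and one vertex~$b_K$ of norm~$R$. Let~$K$ be a crossing cluster with~$\cC(K)<\infty$, and follow a self-avoiding open path from~$a_K$ to~$b_K$. Each edge of this path either lies on a cycle, in which case~$f_K$ does not change along it, or separates~$a_K$ from~$b_K$ in~$\omega$. Every separating edge lies on the path. Hence
\begin{equation}\label{jo:telescope}
\frac1{\cC(K)}=\sum_{xy}\frac{f_K(x)-f_K(y)}{\cC(K)}\,,
\end{equation}
where~$xy$ runs over the separating edges and~$x$ is on the side of~$a_K$.

Closing~$xy$ gives a configuration~$\omega'$ with the same cycles, in which~$K$ is split into clusters~$K_1\ni a_K$ and~$K_2\ni b_K$. Conversely, given~$\omega'$ and two such clusters, opening any available edge from~$K_1$ to~$K_2$ makes~$K=K_1\cup K_2$ a crossing cluster, with the same~$\cC(K)$ and~$f_K$, in which this edge separates~$a_K$ from~$b_K$. By~\eqref{pre:open}, opening the edge multiplies the probability by a factor~$\lambda\in\{v,v/q\}$ that depends on~$\omega'$, $K_1$, and~$K_2$ but not on the edge. Summing~\eqref{jo:telescope} therefore gives
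\begin{equation}\label{jo:identity}
\EE\sum_K\frac1{\cC(K)}=\sum_{\omega'}\phi(\omega')\sum_{(K_1,K_2)}\frac\lambda{\cC(K)}\sum_{xy:\,x\in K_1,\,y\in K_2}\bigl(f_K(x)-f_K(y)\bigr)\,,
\end{equation}
where~$xy$ now runs over the available edges.

No cycle meets both~$K_1$ and~$K_2$, so~\eqref{pre:flux} bounds the innermost sum by~$\cC(K)$. Thus each pair contributes at most~$\beta$. It contributes nothing unless~$f_K$ changes along an edge from~$K_1$ to~$K_2$, and both endpoints of such an edge lie in~$A(r',R')$. In that case~$K_1$ and~$K_2$ are adjacent, $K_1$ contains a crossing cluster of~$A(r,r')$, and~$K_2$ contains a crossing cluster of~$A(R',R)$.

At most~$X(r,r')+X(R',R)$ clusters of~$\omega'$ contain a crossing cluster of one of these two annuli. They are disjoint connected subsets of~$\Z^2$, so their adjacency graph is planar and has at most three times as many edges as vertices. Each edge of this graph appears at most once in~\eqref{jo:identity}, because~$a_K\in K_1$ fixes the order of the pair. This proves the proposition.
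\end{proof}

\section{Iterating over scales}\label{sec:iterate}

In this section we prove Proposition~\ref{pr:annulus} from Proposition~\ref{pr:join} and the following result, whose proof is in Section~\ref{sec:cutoff}.

\begin{proposition}\label{pr:cutoff}
There are universal constants~$c>0$ and~$C<\infty$ such that the following holds. Let~$r=2^j$ with~$j\geq4$ and~$vj\leq c$, let~$A(r,2r)\subset U$, and let~$\phi\in\cM(U)$. Then there are random variables~$\rho(x)$, for~$x\in A(5r/4,7r/4)$, with~$\EE[\rho(x)^4]\leq C$, and an event of probability at least~$1-Cv$ on which some function~$g\colon\Z^2\to[0,1]$ has the following properties. It equals one for~$|x|\leq5r/4$ and zero for~$|x|\geq7r/4$, it is constant on every cycle of~$\omega$, and~$|g(x)-g(y)|\leq\rho(x)/r$ for all neighbors~$x,y\in A(5r/4,7r/4)$.
\end{proposition}

Let
\begin{equation*}
\theta(n)\coloneqq\max\{\phi(0\leftrightarrow\partial\Lambda_n):\phi\in\cM(\Lambda_n)\}\qquad\text{and}\qquad t_j\coloneqq\theta(2^{j-2})^{1/2}\quad\text{for }j\geq2\,.
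\end{equation*}
By Lemma~\ref{le:markov}(i), the sequence~$t_j$ is nonincreasing. An open path from~$0$ to~$\partial\Lambda_{2^{j+m}}$ reaches~$\partial\Lambda_{2^{j-2}}$ and crosses~$A(2^j,2^{j+m})$, so the same lemma gives
\begin{equation}\label{it:product}
t_{j+m+2}^2\leq t_j^2\,M(j,m)\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pr:annulus} assuming Proposition~\ref{pr:cutoff}]
Let~$\varepsilon\coloneqq8^{-26}$.

\emph{Step 1.} We derive two recursions. There are universal constants~$c_0>0$ and~$C_0\geq1$ such that, if~$vJ\leq c_0$, then
\begin{align}
M(j,1)&\leq\tfrac18M(j-4,1)+C_0\beta t_j+\varepsilon&&\text{for }4\leq j<J\,,\label{it:one}\\
M(j,3m)&\leq\tfrac18\max\{M(j,m),M(j+2m,m)\}+\frac{C_0\beta t_j}m+\varepsilon&&\text{for }4\leq j\leq J-3m\,.\label{it:many}
\end{align}
For~\eqref{it:one}, let~$r\coloneqq2^j$, $(r',R',R)\coloneqq(5r/4,7r/4,2r)$, $m\coloneqq1$, and~$I\coloneqq\{j\}$. For~\eqref{it:many}, let~$(r,r',R',R)\coloneqq(2^j,2^{j+m},2^{j+2m},2^{j+3m})$ and~$I\coloneqq\{j+m,\ldots,j+2m-1\}$. In both cases write~$X\coloneqq X(r,R)$, and choose~$\phi\in\cM(A(r,R))$ that maximizes~$\EE[X]$.

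Apply Proposition~\ref{pr:cutoff} at the radius~$2^i$ for each~$i\in I$. Let~$G$ be the intersection of the~$m$ events, so that~$\phi(G^c)\leq Cvm$, and on~$G$ let~$g$ be the average of the~$m$ functions. Then~$g$ equals one for~$|x|\leq r'$, equals zero for~$|x|\geq R'$, and is constant on every cycle. Hence~$\cC(K)$ is at most the energy of~$g$ on the lattice edges within~$K$.

The~$m$ functions change along disjoint sets of edges, and the~$i$th set has at most~$C4^i$ edges. If~$x$ is an endpoint of such an edge, then~$\Lambda_{2^{i-2}}(x)\subset A(r,R)$, and a crossing cluster containing~$x$ reaches the boundary of this box. So~$x$ lies in a crossing cluster with probability at most~$t_j^2$, and the mean of~$\rho(x)^2$ on this event is at most~$Ct_j$ by the Cauchy--Schwarz inequality. Therefore
\begin{equation*}
\EE\Bigl[\mathbf 1_G\sum_K\cC(K)\Bigr]\leq\frac{Ct_j}m\,.
\end{equation*}
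On~$G$ we have~$X^2\leq\sum_K\cC(K)\cdot\sum_K\cC(K)^{-1}$. With~$Y\coloneqq\EE[X(r,r')+X(R',R)]$, Proposition~\ref{pr:join} and the Cauchy--Schwarz inequality give~$\EE[X\mathbf 1_G]\leq(C\beta t_jY/m)^{1/2}$.

By Lemma~\ref{le:markov}(ii) and the choice of~$\phi$, the mean number of other crossing clusters, given that a fixed set is a crossing cluster, is at most~$\EE[X]$. So~$\EE[X^2]\leq\EE[X](1+\EE[X])$, which bounds~$\EE[X\mathbf 1_{G^c}]$ by~$(Cvm)^{1/2}(1+\EE[X])$. For small~$c_0$ we have~$(Cvm)^{1/2}\leq\varepsilon/2$, and so
\begin{equation}\label{it:root}
\EE[X]\leq\Bigl(\frac{C\beta t_j}m\,Y\Bigr)^{1/2}+\varepsilon\,.
\end{equation}

In the second case, $Y\leq M(j,m)+M(j+2m,m)$. In the first case, a crossing cluster of~$A(r,5r/4)$ comes within distance~$r/16$ of one of the boundedly many points~$y\in(r/16)\Z^2$ with~$|y|=9r/8$. It then contains a crossing cluster of~$y+A(r/16,r/8)$, which is a subset of~$A(r,5r/4)$. The same holds for~$A(7r/4,2r)$ with~$|y|=15r/8$, so~$Y\leq CM(j-4,1)$. Inserting these bounds in~\eqref{it:root} and using the inequality between arithmetic and geometric means proves~\eqref{it:one} and~\eqref{it:many}.

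In the remaining steps we assume that all indices are in the ranges of~\eqref{it:one} and~\eqref{it:many}, and we choose~$J$ at the end. No constant depends on~$J$.

\emph{Step 2.} We bound the crossings of long annuli: for~$j\geq4$ and~$m=3^i$,
\begin{equation}\label{it:window}
M(j,m)\leq\frac{5C_0\beta t_j}m+2\varepsilon+8^{-i}C_1\beta
\end{equation}
with a universal constant~$C_1$. Since~$M(j,1)\leq64$ for~$j\leq3$ and~$t_j\leq1\leq\beta$, the recursion~\eqref{it:one} gives~$M(j,1)\leq C_1\beta$ for every~$j$. This is~\eqref{it:window} for~$i=0$. The passage from~$i$ to~$i+1$ follows from~\eqref{it:many}, because~$t_{j+2m}\leq t_j$ and~$\frac58+1\leq\frac53$.

\emph{Step 3.} We make~$t_j$ small and conclude. Since~$8^{-i}\leq m^{-3/2}$, the bound~\eqref{it:window} gives~$M(j,m)\leq\frac14$ for some~$m\leq C(\beta t_j+\beta^{2/3})$, and then~$t_{j+m+2}\leq t_j/2$ by~\eqref{it:product}. Starting from~$j_0\coloneqq4$, we obtain indices~$j_0<j_1<\cdots$ with
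\begin{equation*}
t_{j_k}\leq2^{-k}\qquad\text{and}\qquad j_{k+1}-j_k\leq C\bigl(2^{-k}\beta+\beta^{2/3}\bigr)\,.
\end{equation*}
For~$k\coloneqq\lceil\log_2(C_0\beta/\varepsilon)\rceil$ we have~$j_k\leq C\beta$, and~\eqref{it:one} gives
\begin{equation*}
M(j,1)\leq\tfrac18M(j-4,1)+2\varepsilon\qquad\text{for }j\geq j_k\,.
\end{equation*}
Since~$M(j_k,1)\leq C_1\beta$, it follows that~$M(j,1)\leq3\varepsilon\leq8^{-25}$ for some~$j\leq j_k+C\log(2\beta)$. All the scales used in Steps~2 and~3 have index at most~$C_2\beta$ for a universal constant~$C_2\geq1$. We take~$J\coloneqq\lceil C_2\beta\rceil+1$, which satisfies~$vJ\leq c_0$ when~$v\beta$ is small.
\end{proof}

\section{Cutoff functions that are constant on cycles}\label{sec:cutoff}

In this section we prove Propositions~\ref{pr:long} and~\ref{pr:cutoff} by reducing them to the following bound on an arbitrary network, which we prove in Section~\ref{sec:cycles}.

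\begin{proposition}\label{pr:cycle}
Let~$H$ be a finite connected multigraph, let~$f$ be a function from its vertices to~$[0,1]$, and let~$\Omega$ be a nonempty family of connected spanning subgraphs of~$H$ with two properties:
\begin{enumerate}
\item[(i)] if~$\eta\in\Omega$, then~$\Omega$ contains every connected spanning subgraph whose cycles all lie in~$\eta$;
\item[(ii)] every cycle of every~$\eta\in\Omega$ has a vertex where~$f=0$.
\end{enumerate}
Choose~$\eta\in\Omega$ with probability proportional to~$v^{|\eta|}$. Then, for a universal constant~$C<\infty$,
\begin{equation*}
\PP(\text{some cycle of~$\eta$ has a vertex where }f=1)\leq Cv\,\cE(f)\,.
\end{equation*}
\end{proposition}

\subsection{Flattening a function near cycles}

Let~$\ell_k\coloneqq1000^k$. For a configuration~$\omega$, let~$D_{-1}\coloneqq\emptyset$, and for~$k\geq0$ let the set~$D_k$ of \textbf{defects of level}~$k$ consist of
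\begin{itemize}
\item the vertices of the cycles of~$\omega$ with diameter in~$(\ell_{k-1},\ell_k]$, and
\item the vertices~$x\in D_{k-1}$ such that~$20\ell_{k-1}<|x-y|\leq\ell_k$ for some~$y\in D_{k-1}$.
\end{itemize}
The set~$D_k$ depends only on the cycles of~$\omega$ and increases with~$\omega$. By induction, whether~$x\in D_k$ is determined by the edges in~$\Lambda_{2\ell_k}(x)$. Let
\begin{equation*}
N_n(x)\coloneqq\bigl|\{0\leq k<n:D_k\cap\Lambda_{50\ell_k}(x)\neq\emptyset\}\bigr|\,.
\end{equation*}

\begin{lemma}\label{le:flatten}
Let~$n\geq1$, and let~$g_0\colon\Z^2\to[0,1]$ change by at most~$\lambda$ along each edge. There is a function~$g\colon\Z^2\to[0,1]$, depending on~$\omega$ only through its cycles, such that
\begin{enumerate}
\item[(a)] $g$ is constant on every cycle of diameter at most~$\ell_n$ that has a vertex outside~$D_n$;
\item[(b)] $g(x)=g_0(x)$ whenever~$g_0$ is constant on~$\Lambda_{\ell_n/8}(x)$;
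\item[(c)] $|g(x)-g(y)|\leq\lambda\,5^{N_n(x)}$ for all neighbors~$x$ and~$y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from~$g_0$ and modify it in stages~$k=n-1,\ldots,0$. At stage~$k$, choose by a fixed rule a maximal subset of~$D_k\setminus D_{k+1}$ whose points, the \textbf{centers}, are more than~$20\ell_k$ apart. By the definition of~$D_{k+1}$, the centers are more than~$\ell_{k+1}$ apart. For each center~$u$ and each~$x\in\Lambda_{44\ell_k}(u)$, replace~$g(x)$ by
\begin{equation*}
(1-\psi(x))\,g(x)+\psi(x)\,g(u)\,,\qquad\text{where }\psi(x)\coloneqq\min\Bigl\{1,\,2-\frac{|x-u|}{22\ell_k}\Bigr\}\,.
\end{equation*}
This makes~$g$ constant on~$\Lambda_{22\ell_k}(u)$ and leaves~$g$ unchanged on the boundary of~$\Lambda_{44\ell_k}(u)$.

If~$g$ is constant on~$\Lambda_t(x)$ before stage~$k$, then stage~$k$ does not alter~$g$ on~$\Lambda_{t-44\ell_k}(x)$. Since~$44(\ell_0+\cdots+\ell_{k-1})\leq\ell_k/8$, the value~$g(x)$ is final if~$g$ is constant on~$\Lambda_{\ell_k/8}(x)$ when only the stages below~$k$ remain. For~$k=n$ this gives~(b). For~(a), let the cycle have diameter in~$(\ell_{i-1},\ell_i]$ and a vertex~$x\notin D_n$. Since~$x\in D_i$, we have~$x\in D_k\setminus D_{k+1}$ for some~$i\leq k<n$. The cycle then lies in~$\Lambda_{21\ell_k}(u)$ for a center~$u$ of stage~$k$, so after this stage the values of~$g$ on the cycle are equal and final.

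For an edge~$xy$ in~$\Lambda_{44\ell_k}(u)$, the new value of~$g(x)-g(y)$ is
\begin{equation*}
(1-\psi(x))\bigl(g(x)-g(y)\bigr)+\bigl(\psi(x)-\psi(y)\bigr)\bigl(g(u)-g(y)\bigr)\,.
\end{equation*}
A path of at most~$88\ell_k$ edges in the box joins~$u$ to~$y$, so this is at most five times the largest old change of~$g$ along an edge of the box. Trace this bound back from a given edge at~$x$ through the stages~$0,1,\ldots,n-1$. The edge reached at stage~$k$ is within distance~$1+88(\ell_0+\cdots+\ell_{k-1})\leq\ell_k$ of~$x$. So stage~$k$ contributes a factor five only if one of its centers is within distance~$45\ell_k$ of~$x$, which proves~(c).
\end{proof}

\subsection{Defects are rare}

Let~$\Def_k(y)$ be the event that~$D_k$ meets~$\Lambda_{\ell_k}(y)$, which is determined by the edges in~$\Lambda_{3\ell_k}(y)$. For~$k\geq1$, let~$\Exit_k(y)$ be the event that some cycle meets~$\Lambda_{\ell_k/8}(y)$ and is not contained in~$\Lambda_{\ell_k/2}(y)$. Define
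\begin{equation*}
d_k\coloneqq\max_{\phi\in\cM(\Lambda_{5\ell_k})}\phi(\Def_k(0))\qquad\text{and}\qquad\mu_k\coloneqq\max_{\phi\in\cM(\Lambda_{\ell_k})}\EE_\phi\bigl[5^{4N_k(0)}\bigr]\,.
\end{equation*}
By Lemma~\ref{le:markov}(i), these bounds also hold for translates of the boxes inside a larger set, conditionally on the other edges.

\begin{lemma}\label{le:exit}
Let~$k\geq1$, $\Lambda_{5\ell_k}(y)\subset U$, and~$\phi\in\cM(U)$. Given the edges outside~$E(\Lambda_{5\ell_k}(y))$, the event~$\Exit_k(y)\setminus\Def_k(y)$ has probability at most~$Cv\mu_k$.
\end{lemma}

\begin{proof}
Let~$W\coloneqq\Lambda_{\ell_k/2}(y)$, and let~$Z$ be the set of edges on cycles of~$\omega[W]$. Condition on the edges outside~$E(W)$, which induce a boundary condition~$\pi$ on~$W$, on the set~$Z$, and on the partition of~$W$ into the components of~$\omega[W]^\pi$. If~$Z$ has a defect of level~$k$, then~$\Def_k(y)$ occurs, so assume that it has none.

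Apply Lemma~\ref{le:flatten} with~$n=k$ to the configuration~$Z$ and to the function that equals one for~$|x-y|\leq\ell_k/4$, equals zero for~$|x-y|\geq3\ell_k/8$, and is linear in~$|x-y|$ in between. Since~$W$ has diameter~$\ell_k$, the resulting function~$g$ is constant on every cycle of~$Z$. It equals one on~$\Lambda_{\ell_k/8}(y)$ and zero on~$\partial W$.

For each component of~$\omega[W]^\pi$, form a multigraph~$H$ from its vertices and the available edges of~$E(W)$ between them, by identifying the blocks of~$\pi$ and contracting~$Z$. Then~$g$ defines a function on~$H$. Let~$\Omega$ be the family of connected spanning subgraphs~$\eta$ of~$H$ such that every lattice cycle in~$\eta\cup Z$ lies in~$Z$. Under our conditioning, the open edges of~$H$ form an element~$\eta$ of~$\Omega$ chosen with probability proportional to~$v^{|\eta|}$.

We check the hypotheses of Proposition~\ref{pr:cycle}. The edges outside~$Z$ of a lattice cycle form a union of cycles of~$H$, which gives~(i). A cycle of~$H$ that avoids the images of~$\partial W$ can be completed by paths in~$Z$ to a lattice cycle not contained in~$Z$. So no element of~$\Omega$ contains it, which gives~(ii).

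On~$\Exit_k(y)$, follow the cycle in the definition of this event from~$\Lambda_{\ell_k/8}(y)$ to the first edge along which~$g$ changes. This edge belongs to~$E(W)\setminus Z$ and has an endpoint where~$g=1$. Its endpoints remain connected in~$\omega[W]^\pi$ when it is closed, so it lies on an open cycle of one of the multigraphs~$H$. By Proposition~\ref{pr:cycle}, summed over the components, and by Lemma~\ref{le:flatten}(c), the conditional probability of~$\Exit_k(y)$ is at most
\begin{equation*}
Cv\sum_{xx'\in E(W)}\bigl(g(x)-g(x')\bigr)^2\leq Cv\,\ell_k^{-2}\sum_{x\in W}5^{2N_k(x)}\,.
\end{equation*}
Here~$N_k$ is computed for~$Z$, and computing it for~$\omega$ can only increase it. Given the edges outside~$E(\Lambda_{5\ell_k}(y))$, each term of the last sum has mean at most~$\mu_k$, and the lemma follows.
\end{proof}

\begin{lemma}\label{le:defects}
There are universal constants~$c_1>0$ and~$C_3<\infty$ such that~$d_k\leq C_3v$ and~$\mu_k\leq5^{13}$ whenever~$v(k+1)\leq c_1$.
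\end{lemma}

\begin{proof}
For~$k\geq1$, call the points of~$(\ell_k/8)\Z^2$ the \textbf{grid points of level}~$k$.

\emph{Step 1.} We bound~$d_k$ in terms of lower levels:
\begin{equation}\label{cu:d}
d_k\leq Cv\quad\text{for }k\leq2\,,\qquad d_k\leq C\bigl(v\mu_{k-2}+d_{k-2}^2+d_{k-1}^2\bigr)\quad\text{for }k\geq3\,.
\end{equation}
Every defect lies on a cycle, so~\eqref{pre:cycle-edge} gives the first bound. Let~$k\geq3$, and suppose that~$\Def_k(0)$ occurs.

If the defect is of the first kind, then a cycle in~$\Lambda_{2\ell_k}$ has two vertices more than~$\ell_{k-1}$ apart. So~$\Exit_{k-2}$ occurs at two grid points of level~$k-2$ in~$\Lambda_{3\ell_k}$ whose boxes of radius~$5\ell_{k-2}$ are disjoint. Either~$\Exit_{k-2}\setminus\Def_{k-2}$ occurs at one of them, or~$\Def_{k-2}$ occurs at both. If the defect is of the second kind, then~$\Def_{k-1}$ occurs at two grid points of level~$k-1$ in~$\Lambda_{3\ell_k}$ whose boxes of radius~$5\ell_{k-1}$ are disjoint. The number of these grid points is bounded by a universal constant, so Lemmas~\ref{le:markov}(i) and~\ref{le:exit} give~\eqref{cu:d}.

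\emph{Step 2.} We bound~$\mu_n$ in terms of lower levels:
\begin{equation}\label{cu:mu}
\mu_n\leq5^{12}\prod_{3\leq k<n}\bigl(1+C(v\mu_{k-2}+d_{k-2}+d_{k-1})\bigr)\,.
\end{equation}
Let~$\phi\in\cM(\Lambda_{\ell_n})$, and for~$k<n$ let~$B_k$ be the event that~$D_k$ meets~$\Lambda_{50\ell_k}$. This event is determined by~$\omega[\Lambda_{52\ell_k}]$. Suppose that~$k\geq3$ and that~$B_k$ occurs. Then either a cycle of diameter more than~$\ell_{k-1}$ has a vertex in~$\Lambda_{51\ell_k}\setminus\Lambda_{\ell_{k-1}/2}$, or~$D_{k-1}$ has a vertex in~$\Lambda_{51\ell_k}\setminus\Lambda_{10\ell_{k-1}}$. In the first case~$\Exit_{k-2}(y)$ occurs at the nearest grid point~$y$ of level~$k-2$, and in the second case~$\Def_{k-1}(y)$ occurs at the nearest grid point~$y$ of level~$k-1$. The corresponding box~$\Lambda_{5\ell_{k-2}}(y)$ or~$\Lambda_{5\ell_{k-1}}(y)$ lies in~$\Lambda_{\ell_n}$ and is disjoint from~$\Lambda_{52\ell_{k-2}}$. By Lemma~\ref{le:exit} and a union bound,
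\begin{equation*}
\phi\bigl(B_k\bigm|\omega[\Lambda_{52\ell_{k-2}}]\bigr)\leq s_k\coloneqq C(v\mu_{k-2}+d_{k-2}+d_{k-1})\,.
\end{equation*}
The conditioning determines~$B_0,\ldots,B_{k-2}$. Hence the mean of~$\prod_k5^{8\cdot\mathbf 1_{B_k}}$, where~$k$ runs over the integers of one parity in~$[3,n)$, is at most~$\prod_k(1+5^8s_k)$. The levels~$0$, $1$, and~$2$ contribute at most~$5^{12}$ to~$5^{4N_n(0)}$, and the Cauchy--Schwarz inequality applied to the two parities gives~\eqref{cu:mu}.

\emph{Step 3.} We close the induction. Let~$C$ be a constant that serves in both~\eqref{cu:d} and~\eqref{cu:mu}, and let~$C_3\coloneqq2\cdot5^{13}C$. If the lemma holds at the levels below~$k$, then
\begin{equation*}
d_k\leq\tfrac12C_3v+2CC_3^2v^2\qquad\text{and}\qquad\mu_k\leq5^{12}\exp\bigl(C(5^{13}+2C_3)vk\bigr)\,.
\end{equation*}
For small~$c_1$, these are at most~$C_3v$ and~$5^{13}$ when~$v(k+1)\leq c_1$.
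\end{proof}

By Lemmas~\ref{le:exit} and~\ref{le:defects}, if~$n\geq1$, $v(n+1)\leq c_1$, and~$\Lambda_{5\ell_n}(y)\subset U$, then every~$\phi\in\cM(U)$ satisfies
\begin{equation}\label{cu:final}
\phi\bigl(\Exit_n(y)\cup\Def_n(y)\bigr)\leq Cv\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pr:long}]
For~$r<10^5$ the bound follows from~\eqref{pre:cycle-edge}. Otherwise let~$n\geq1$ be the largest integer with~$\ell_n\leq r/100$. A cycle of diameter at least~$r/2$ that meets~$\Lambda_r$ causes~$\Exit_n(y)$ at a grid point~$y$ of level~$n$ within distance~$\ell_n/8$ of~$\Lambda_r$. There are boundedly many such points, and~\eqref{cu:final} applies to each of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:cutoff}]
Let~$g_0$ equal one for~$|x|\leq11r/8$, equal zero for~$|x|\geq13r/8$, and be linear in~$|x|$ in between. For~$r<10^5$, take~$g\coloneqq g_0$ and~$\rho\coloneqq4$ on the event that no edge of~$A(r,2r)$ lies on a cycle, and use~\eqref{pre:cycle-edge}.

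Otherwise let~$n\geq1$ be the largest integer with~$\ell_n\leq r/100$, obtain~$g$ from~$g_0$ by Lemma~\ref{le:flatten}, and let~$\rho(x)\coloneqq4\cdot5^{N_n(x)}$. Parts~(b) and~(c) of that lemma give the boundary values and the bound on the changes of~$g$, and Lemma~\ref{le:defects} gives~$\EE[\rho(x)^4]\leq4^4\cdot5^{13}$. By~\eqref{cu:final}, with probability at least~$1-Cv$ neither~$\Exit_n$ nor~$\Def_n$ occurs at any grid point of level~$n$ within distance~$\ell_n/8$ of~$A(5r/4,7r/4)$. On this event, every cycle that meets~$A(5r/4,7r/4)$ has diameter at most~$\ell_n$ and a vertex outside~$D_n$, so~$g$ is constant on it by part~(a). Every other cycle lies on one side of this annulus, where~$g$ is constant.
\end{proof}

\section{A first moment for long cycles}\label{sec:cycles}

In this section we prove Proposition~\ref{pr:cycle}, whose notation we keep. Section~\ref{ssec:ears} contracts the cycles on which~$f$ is small, splits what remains of the cycles into paths, and bounds the mean number of these paths along which~$f$ varies by a given amount. Section~\ref{ssec:levels} shows that a cycle reaching~$f=1$ forces many such paths at some level of contraction.

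\subsection{Removing an ear}\label{ssec:ears}

Fix a vertex of~$H$ as the root. For an edge set~$S$, let~$\cyc(S)$ be the dimension of its cycle space. For~$0<a<1$, let~$S_a$ be the union of the cycles of~$\eta$ on which~$f\leq a$, and let
\begin{equation*}
\kappa(a)\coloneqq\cyc(\eta)-\cyc(S_a)\,.
\end{equation*}
The function~$h\coloneqq\max\{f,a\}$ is well defined on the contracted multigraph~$H/S_a$, where its energy is at most~$\cE(f)$.

The \textbf{core} at level~$a$ is the graph~$\Gamma$ obtained from~$\eta/S_a$ by repeatedly deleting vertices of degree one other than the root. It is connected, and~$\cyc(\Gamma)=\kappa(a)$. Its \textbf{nodes} are the root and the vertices of degree at least three. Its edges are partitioned into \textbf{ears}, which are paths or cycles that start and end at nodes and pass through no other node. An ear is \textbf{removable} if it lies on a cycle of~$\Gamma$, and its \textbf{range} is the interval from the minimum to the maximum of~$h$ on its vertices. If there are~$V$ nodes and~$L$ ears, then~$L-V+1=\kappa(a)$ and~$2L\geq3(V-1)$, so
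\begin{equation}\label{cy:ears}
\text{the core at level~$a$ has at most~$3\kappa(a)$ ears}\,.
\end{equation}

\begin{lemma}\label{le:ears}
Let~$0<a<1$, $\alpha\geq a$, and~$\delta>0$. The mean number of removable ears of the core at level~$a$ whose range contains~$[\alpha,\alpha+2\delta]$ is at most~$2v\,\cE(f)/\delta^2$.
\end{lemma}

\begin{proof}
Call an ear or a closed walk \textbf{long} if it has a vertex with~$h\leq\alpha$ and a vertex with~$h\geq\alpha+2\delta$.

\emph{Step 1.} We compare a core with the core that remains after an ear is removed. Let~$(S,\Gamma)$ be a possible value of~$S_a$ and the core. Every~$\eta$ with these values is the union of~$S$, $\Gamma$, and a spanning forest of~$H/S$ rooted at~$\Gamma$. Conversely, every such forest gives a connected spanning subgraph with the same cycles, which belongs to~$\Omega$ by~(i) and has the same values~$(S,\Gamma)$. With~$F$ counting rooted spanning forests of~$H/S$, we therefore have
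\begin{equation}\label{cy:law}
\PP(S,\Gamma)\propto v^{\cyc(S)+\cyc(\Gamma)}F(\Gamma)\,.
\end{equation}

Deleting from~$\eta$ one edge of a long removable ear gives, by~(i), an element of~$\Omega$ with the same set~$S$ and with a core~$\Gamma'$ that satisfies~$\cyc(\Gamma')=\cyc(\Gamma)-1$. If the ear is a cycle attached at a node of degree three other than the root, then~$\Gamma'$ is obtained by deleting this ear and the other ear at that node. Otherwise only the ear itself is deleted. In both cases the deleted edges, suitably oriented, form an extension of~$\Gamma'$ in the sense of Section~\ref{ssec:excursions}, in the multigraph~$H/S$ with its loops removed. In the first case the extension ends by closing a long cycle outside~$\Gamma'$. In the second case it ends in~$\Gamma'$, and we orient it so that it visits~$\{h\leq\alpha\}$ and later~$\{h\geq\alpha+2\delta\}$. Call the extensions of these two kinds \textbf{counted}.

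The core~$\Gamma'$ and the extension determine~$\Gamma$ and the ear. By~\eqref{cy:law} and~\eqref{pre:extension}, the mean number of long removable ears is thus at most
\begin{equation}\label{cy:sum}
v\sum_{(S,\Gamma')}\PP(S,\Gamma')\sum_\sigma(\text{weight of }\sigma)\cdot(\text{number of occurrences of counted extensions in }\sigma)\,,
\end{equation}
where~$\sigma$ runs over the excursions from~$\Gamma'$.

\emph{Step 2.} We bound the number of occurrences by a number of upcrossings. For a walk~$\sigma$, let~$u(\sigma)$ be the number of upcrossings of~$[\alpha,\alpha+\delta]$ by~$h$ along~$\sigma$ plus the number of upcrossings of~$[\alpha+\delta,\alpha+2\delta]$. Erasing a closed subwalk does not increase~$u$.

Erasing a long closed subwalk decreases~$u$ by at least one. Indeed, if its base point has~$h\geq\alpha+\delta$, then the subwalk descends to~$\{h\leq\alpha\}$ and returns, which adds an upcrossing of the lower interval to those of the rest of the walk. If its base point has~$h\leq\alpha+\delta$, then the subwalk rises to~$\{h\geq\alpha+2\delta\}$ and returns, which adds an upcrossing of the upper interval.

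Now erase the loops in the interior of an excursion~$\sigma$ one at a time, in chronological order. Each occurrence of a counted extension of the first kind erases a long closed subwalk. A counted extension of the second kind can occur only at the last step, and then the walk that remains has~$u\geq1$. So the number of occurrences is at most~$u(\sigma)$.

\emph{Step 3.} We sum over the excursions. An upcrossing of~$[\alpha,\alpha+\delta]$ is a subwalk from~$I\coloneqq\{h\leq\alpha\}$ to~$O\coloneqq\{h\geq\alpha+\delta\}$ with no interior vertex in~$I\cup O$. Fix this subwalk. The part of the excursion after it, and the reversal of the part before it, are weighted as random walks run until they hit~$\Gamma'$, so each contributes a total factor of at most one. By~\eqref{pre:walks}, the weighted number of upcrossings is at most~$\cC(I\leftrightarrow O)$, or zero if~$I$ or~$O$ is empty. Truncating~$(\alpha+\delta-h)/\delta$ to~$[0,1]$ shows that~$\cC(I\leftrightarrow O)\leq\cE(f)/\delta^2$. The same bound holds for the upper interval. So the inner sum in~\eqref{cy:sum} is at most~$2\cE(f)/\delta^2$, which proves the lemma.
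\end{proof}

\subsection{Choosing the level}\label{ssec:levels}

\begin{proof}[Proof of Proposition~\ref{pr:cycle}]
For~$j\geq1$, let~$a_j\coloneqq2^{-j-1}$, and divide~$[a_j,2a_j]$ into~$96$ intervals of equal length. Let~$Y_j$ be the number of removable ears of the core at level~$a_j$ whose range contains one of these intervals. By Lemma~\ref{le:ears},
\begin{equation}\label{cy:mean}
\EE[Y_j]\leq C\,4^jv\,\cE(f)\,.
\end{equation}
Suppose that some cycle of~$\eta$ has a vertex where~$f=1$. We show that~$Y_j\geq8^{j-1}/2$ for some~$j\geq1$. The proposition then follows from~\eqref{cy:mean}, Markov's inequality, and a sum over~$j$.

The function~$\kappa$ is nonincreasing and bounded, and~$\kappa(1/2)\geq1$. Let~$j\geq1$ be the least integer with~$\kappa(a_j)\leq8\kappa(2a_j)$, and write~$a\coloneqq a_j$ and~$k\coloneqq\kappa(2a)$. Then~$k\geq8^{j-1}$, and by~\eqref{cy:ears} the core at level~$a$ has at most~$24k$ ears.

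Fix~$t\in(a,2a)$, and let~$T$ consist of one edge from each removable ear whose range contains~$t$. We claim that~$|T|\geq k$. Let~$\gamma$ be a cycle of~$\eta$ with a vertex where~$f>t$. By~(ii), some edge of~$\gamma$ goes from~$\{f\leq t\}$ to~$\{f>t\}$. This edge is not in~$S_a$, so it lies on a cycle of~$\eta/S_a$ made of edges of~$\gamma$. That cycle contains the whole ear of the edge, this ear is removable, and its range contains~$t$. Hence~$\gamma$ meets~$T$. It follows that all cycles of~$\eta\setminus T$ lie in~$S_t$, and so
\begin{equation*}
|T|\geq\cyc(\eta)-\cyc(\eta\setminus T)\geq\kappa(t)\geq k\,.
\end{equation*}

Integrating over~$t$ shows that the ranges of the removable ears meet~$[a,2a]$ in intervals of total length at least~$ak$. The intervals shorter than~$a/48$ have total length at most~$ak/2$, and no interval is longer than~$a$. So at least~$k/2$ of them have length at least~$a/48$, and each of these contains one of the~$96$ intervals above. Thus~$Y_j\geq k/2\geq8^{j-1}/2$.
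\end{proof}

\end{document}
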